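\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{claim}[lemma]{Claim}
\newcommand{\gain}{\operatorname{gain}}
\newcommand{\loss}{\operatorname{loss}}
\newcommand{\dfc}{\operatorname{def}}

\title{A Stretched-Exponential Lower Bound for\\ Acyclic Unique Sink Orientations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Acyclic Unique Sink Orientations (AUSO) are the standard abstract model for the simplex method on cubes and for strategy improvement in games. The best published lower bound for finding their sink, due to Schurr and Szab\'o, is $\Omega(n^2/\log n)$ vertex evaluations for deterministic algorithms. We raise it to $2^{\Omega(n^{1/16})}$. The algorithm may jump between arbitrary vertices, and it may also be told the objective value of every vertex it evaluates. In particular, completely unimodal functions on the cube cannot be minimized in deterministic quasipolynomial time. The same bound holds for merely finding a vertex with fewer than $3n/4$ outgoing edges.
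\end{abstract}

\section{Introduction}

The simplex method uses very little of the geometry of a linear program. It is correct because the objective function has a single local optimum on every face of the polytope. Strategy improvement for stochastic games is correct for the same reason. A basic question is whether this property alone is enough for an efficient algorithm. Kalai~\cite{kalai} and Matou\v{s}ek, Sharir and Welzl~\cite{msw} showed that it suffices for a \emph{randomized} subexponential algorithm, and Ludwig~\cite{ludwig} carried this over to games.

On the $n$-dimensional cube, functions with this property are called \emph{completely unimodal}~\cite{hammer,wh}. Directing every edge towards its better endpoint gives an \emph{acyclic unique sink orientation} (AUSO). Without acyclicity one obtains the unique sink orientations (USO) of Stickney and Watson~\cite{stiwat} and Szab\'o and Welzl~\cite{sw}. An algorithm may ask for the orientation of the edges at any vertex, and has to find the global sink. The Fibonacci Seesaw does so deterministically with $O(1.61^n)$ such vertex evaluations~\cite{sw}. On AUSO, Random Facet needs at most $e^{2\sqrt n}$ in expectation~\cite{g02}, which Hansen and Zwick~\cite{hz26} have just improved to $e^{\sqrt{(2+o(1))n}}$.

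Many individual algorithms are known to be slow on AUSO, among them Bottom Antipodal~\cite{ss05}, Random Edge~\cite{ms06,hz16} and several history-based rules~\cite{thomas}. These constructions are tailored to their target. G\"artner and Thomas~\cite{gt} made this precise through the notion of niceness: a single deterministic algorithm solves the hard instances for Random Facet and Bottom Antipodal in polynomial time. Against \emph{all} deterministic algorithms, the best published bound is the $\Omega(n^2/\log n)$ of Schurr and Szab\'o~\cite{ss04}.

The gap has recently become more interesting. Quasipolynomial algorithms have been announced for turn-based stochastic games~\cite{openai} and for $\ell_\infty$-contractions~\cite{sf}. One may therefore hope that, as happened with Random Facet, unimodality is all that such algorithms need.

In this paper we show that, for deterministic algorithms, it is not. Every deterministic algorithm needs $2^{\Omega(n^{1/16})}$ vertex evaluations on some $n$-dimensional AUSO (Theorem~\ref{thm:main}). This remains true if it also sees objective values (Theorem~\ref{thm:values}). We prove nothing about randomized algorithms.

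As in~\cite{ss04}, we use an adversary who decides only after the fact which face contains the sink. Our adversary tries to answer with outgoing edges, and pays for every edge that it has to declare incoming. Whenever the number of queries has doubled, it \emph{rebuilds} the orientation, a schedule known from the logarithmic method of Bentley and Saxe~\cite{bs}. The rebuilt orientation agrees with all earlier answers. The rest of the cube is cut into faces, each of which either has few fixed incoming coordinates or has many more outgoing than incoming ones. The game then starts afresh in each face.

The difficulty is to rebuild many times without creating a cycle, and without losing a constant factor each time. In Section~\ref{sec:prelim} we express acyclicity as a monotonicity property. In Section~\ref{sec:blocks} we use a convex program to construct monotone tests that can be passed only at the price of many outgoing edges. Section~\ref{sec:schemes} describes the adversary's bookkeeping, and Section~\ref{sec:rebuild} the rebuilding step. The lower bounds follow in Section~\ref{sec:bound}.

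\section{Preliminaries}\label{sec:prelim}

Let $V$ be a finite set of coordinates. The vertices of the cube $Q^V$ are the subsets of $V$, and $Q^n=Q^{[n]}$. We write $v_i=1$ if $i\in v$ and $v_i=0$ otherwise, and $\oplus$ denotes the symmetric difference. An orientation of the edges is a USO if each nonempty face has exactly one sink. Its \emph{outmap} $s$ assigns to a vertex the set of coordinates of its outgoing edges. A \emph{vertex evaluation}, or query, reveals $s(v)$ for one vertex $v$.

\begin{lemma}[\cite{sw}]\label{lem:sw}
A map $s:Q^V\to 2^V$ is the outmap of a USO if and only if $(s(u)\oplus s(v))\cap(u\oplus v)\neq\emptyset$ for all $u\ne v$.
\end{lemma}

We will use a standard tail bound. Suppose that each of $h$ events has probability at most $p$, whatever the outcome of the previous ones. Then, for $x\ge 6hp$,
\begin{equation}\label{eq:tail}
\Pr[\text{at least $x$ of the events occur}]\le 2^{-x}.
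\end{equation}
Indeed, the probability is at most $\binom{h}{\lceil x\rceil}p^{\lceil x\rceil}\le (e/6)^{\lceil x\rceil}$.

\subparagraph*{Profiles, cells and chains.}
The following language is a form of the correspondence between USO and cube tilings, see~\cite{bdw}. A \emph{literal} is a pair $(i,d)$ of a coordinate $i$ and a \emph{direction} $d\in\{0,1\}$. It stands for an edge on coordinate $i$ that points towards the value $d$. A \emph{profile} is an arbitrary set of literals. The profile of a vertex $v$ is $\{(i,1-v_i): i\in V\}$, the set of literals that point away from $v$.

A \emph{cell} consists of a set of \emph{fixed} coordinates, each with a direction and a label, \emph{outgoing} or \emph{incoming}. The other coordinates are \emph{free}. We identify a cell with the set of profiles that contain all its outgoing literals and none of its incoming literals. The vertices whose profiles lie in a cell form a face, and the cell prescribes the orientation of the edges leaving this face.

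For sets $R,R'$ of profiles we write $R\prec R'$ if no profile in $R$ is a subset of a profile in $R'$. Such sets are disjoint. A \emph{chain} is a sequence of cells $C_1,C_2,\ldots$ with $C_j\prec C_{j'}$ for all $j<j'$. To \emph{split} a cell along a free coordinate $i$ in direction $d$ is to replace it by its two halves, first the one in which $(i,d)$ is outgoing and then the one in which it is incoming. Splitting or deleting a cell of a chain gives a chain.

\begin{lemma}\label{lem:auso}
Consider a chain that covers all profiles and whose cells fix all coordinates. Let $s(v)$ be the set of outgoing coordinates of the cell that contains the profile of $v$. Then $s$ is the outmap of an AUSO, and every edge leads from an earlier to a later cell.
\end{lemma}
\begin{proof}
Each cell contains the profile of exactly one vertex. Let the cell $C$ of $u$ precede the cell $C'$ of $v$. The smallest profile in $C$ is not a subset of the largest profile in $C'$. Hence some literal $(i,d)$ is outgoing in $C$ and incoming in $C'$. This means that $i\in u\oplus v$ and $i\in s(u)\setminus s(v)$, so Lemma~\ref{lem:sw} applies. If $u$ and $v$ are adjacent, then $i$ is the coordinate of their edge, which thus points to $v$.
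\end{proof}

\subparagraph*{Parameters.}
Throughout, $L$ is a sufficiently large integer. The adversary will answer $2^L$ queries, and all coordinate sets satisfy $|V|\le 2^{L-3}$. We set
\[
\kappa=128L,\qquad b=10^{17}L^5,\qquad r=2\cdot 10^7L^3,\qquad \Delta=10^8L^2rb^2,
\]
so that $\Delta=\Theta(L^{15})$. For $0\le \ell\le L$ we set
\[
\rho_\ell=(L+\ell)\Delta,\qquad \varepsilon_\ell=\frac1{10}+\frac{\ell}{10L}\le\frac15 .
\]

\section{Blocks}\label{sec:blocks}

A \emph{block} is a nonempty set $\beta$ of at most $b$ coordinates, together with a direction for each of them and a chain $P_1,\ldots,P_h$ that covers all profiles. The cells $P_j$ fix only coordinates of $\beta$, and only in the given directions. Since the chain covers all profiles, every \emph{initial union} $P_1\cup\cdots\cup P_j$ is closed under supersets.

A cell of $\beta$ is \emph{rich} if it has at least $|\beta|/\kappa$ outgoing coordinates, and at least $20$ times as many outgoing as incoming ones. The next lemma says that many prescribed sets of outgoing literals can be covered monotonically by rich cells. Strictly convex programs were used to produce USO by G\"artner and Schurr~\cite{gs}. Our objective is the usual exponential potential~\cite{ahk}, and the sampling argument at the end is Maurey's~\cite{pisier}.

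\begin{lemma}\label{lem:block}
Let $\beta$ be a set of $b$ coordinates with directions $c_i$, and let $Z_1,\ldots,Z_T\subseteq\beta$, where $1\le T\le 2^L$ and $|Z_k|\ge 2b/\kappa$. Then $\beta$ can be made into a block with an initial union $G$ such that all cells of $G$ are rich and, for every $k$, each profile that contains $\{(i,c_i):i\in Z_k\}$ lies in $G$.
\end{lemma}
\begin{proof}
Let $\delta=2/\kappa$, $\sigma=\delta^2/8000$, $w=\delta/\sigma^2$ and $\gamma=\sigma^2/(2L)$. Note that $w$ is an integer. Call $\hat p\in\mathbb R^\beta$ \emph{simple} if it is the average of the indicator vectors of $w$ sets $Z_k$, with repetitions allowed.

Choose $\theta_i\in[0,\delta/4]$ uniformly and independently for $i\in\beta$. For a fixed simple $\hat p$, the event $|\hat p_i-\theta_i|\le2\sigma$ has probability at most $\delta/500$. There are at most $2^{Lw}$ simple vectors, and $Lw<\delta b/80$ by the choice of $b$. By~\eqref{eq:tail} we can therefore fix $\theta$ such that
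\begin{equation}\label{eq:fringe}
|\{i:|\hat p_i-\theta_i|\le2\sigma\}|\le \delta b/80\qquad\text{for every simple }\hat p .
\end{equation}

Only the literals $(i,c_i)$ matter, so we regard a profile as a set $x\subseteq\beta$. The function
\[
\Phi(y)=\ln\sum_{k=1}^T\exp\Big(-\sum_{i\in Z_k}y_i\Big)+\sum_{i\in\beta}\Big(\theta_iy_i+\frac\gamma2y_i^2\Big)
\]
is strongly convex. Let $y(x)$ be its unique minimizer subject to $y\ge0$ and $y_i=0$ for $i\in x$. Given $y$, let $\alpha$ be the probability distribution with $\alpha_k$ proportional to $\exp(-\sum_{i\in Z_k}y_i)$, and let $p_i=\sum_{k:i\in Z_k}\alpha_k$. Then $\partial_i\Phi(y)=\theta_i+\gamma y_i-p_i$.

Let $y$ be one of the minimizers, and put
\[
\mathrm{In}=\{i:y_i>0\},\qquad \mathrm{Out}=\{i:y_i=0,\ p_i>\theta_i\}.
\]
By the optimality conditions, $p_i=\theta_i+\gamma y_i$ on $\mathrm{In}$. Moreover, $y(x)=y$ holds exactly when $x$ contains $\mathrm{Out}$ and avoids $\mathrm{In}$. So the profiles with minimizer $y$ form a cell.

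Order these cells by decreasing value $\Phi(y)$, breaking ties arbitrarily. If $x\subseteq x'$, then $y(x')$ is feasible for $x$. Hence $x'$ lies in the same cell as $x$ or has strictly larger value. Thus the cells form a chain. Let $G$ be the union of the cells of nonnegative value. If $Z_k\subseteq x$, then $\Phi\ge0$ on the whole feasible set, so $x\in G$.

It remains to show that a cell with $\Phi(y)\ge0$ is rich. The first term of $\Phi(y)$ equals $H-\sum_ip_iy_i$, where $H\le \ln T\le L$ is the entropy of $\alpha$. Therefore $\Phi(y)=H-\frac\gamma2\|y\|^2$, and $\gamma y_i\le\sqrt{2\gamma L}=\sigma$ for all $i$. It follows that $p_i\le\delta/2$ outside $\mathrm{Out}$. Since $\sum_ip_i\ge\delta b$ and $p_i\le 1$, we get $|\mathrm{Out}|\ge\delta b/2=b/\kappa$.

Now draw $w$ indices independently from $\alpha$, and let $\hat p$ be the resulting simple vector. For $i\in\mathrm{In}$ we have $|p_i-\theta_i|\le\sigma$, and $\hat p_i$ has mean $p_i$ and variance at most $p_i/w\le\sigma^2/2$. By Chebyshev's inequality, $|\hat p_i-\theta_i|\le2\sigma$ with probability at least $1/2$. Some outcome satisfies this for at least half of $\mathrm{In}$. Then~\eqref{eq:fringe} gives $|\mathrm{In}|\le\delta b/40\le|\mathrm{Out}|/20$.
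\end{proof}

\section{Schemes}\label{sec:schemes}

The adversary keeps a chain together with a record of how it was obtained. This record is a tree whose nodes describe sets of profiles.

A \emph{description} consists of the following data.
\begin{itemize}
\item A family of blocks $\beta$, each with a \emph{condition} $U_\beta$. A block is either \emph{active} or \emph{settled}. If it is active, $U_\beta$ is an initial union and its \emph{support} is $\beta$. If it is settled, $U_\beta$ is a single rich cell of $\beta$ and its support is the set of coordinates fixed by this cell.
\item A \emph{frame}, that is, a set $X$ of coordinates and a chain $A$ whose cells fix exactly the coordinates in $X$. The set $X$ and the supports are pairwise disjoint.
\item A set $N$ of \emph{spoiled} coordinates. It contains $X$ and the incoming coordinates of the settled blocks, and it may meet the supports elsewhere too.
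\end{itemize}
The \emph{region} of the description is $(\bigcup A)\cap\bigcap_\beta U_\beta$. The \emph{trivial} description has no blocks and $X=N=\emptyset$, and its region consists of all profiles.

A description can produce children by one of four \emph{steps}. Data that are not mentioned are inherited, and children with an empty region are omitted.
\begin{description}
\item[Frame step.] Partition $A$ into two subchains, one for each child, such that the regions of the first and the second child satisfy $R^+\prec R^-$.
\item[Block step.] Take an active block with $U_\beta=P_1\cup\cdots\cup P_j$. In the first child its condition is $P_1\cup\cdots\cup P_{j-1}$. In the second child, if $P_j$ is rich, the block is settled with condition $P_j$ and the incoming coordinates of $P_j$ are added to $N$. If $P_j$ is not rich, the block is dropped, every frame cell is intersected with $P_j$, and $\beta$ is added to $N$.
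\item[Creation.] Add a new active block, disjoint from $X$ and the supports, whose condition is the set of all profiles.
\item[Rewriting.] Pass to another description of the same region by changing the frame, dropping some blocks and enlarging $N$. Every dropped block must be contained in the new $N$.
\end{description}

A \emph{scheme} on $V$ is a finite tree grown from the trivial description by such steps, with some of its leaves \emph{marked}. At every leaf, all blocks are settled and the region is a cell. At an unmarked leaf we also require that $A$ is a single cell and that every spoiled coordinate lies in $X$ or in a support.

We write $R_u,X_u,A_u,N_u$ for the region and the data of a node $u$. Whenever a node has two children, their regions partition its region and satisfy $R^+\prec R^-$. So the leaves, read from left to right, form a chain that covers all profiles.

\subparagraph*{Gain and loss.}
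An active block is \emph{rich} if all cells in its condition are rich, and \emph{pending} otherwise. A newly created block is pending, because the cell of the empty profile is not rich. For a settled block, let $o_\beta$ be the number of outgoing coordinates of $U_\beta$. We define
\[
\gain(u)=\sum_{\beta\text{ settled}}o_\beta+\sum_{\beta\text{ rich}}\frac{|\beta|}{\kappa},\qquad
\loss(u)=|N_u|+\sum_{\beta\text{ rich}}\frac{|\beta|}{20\kappa}+\sum_{\beta\text{ pending}}|\beta| ,
\]
and the \emph{deficit} $\dfc_\ell(u)=\loss(u)-\varepsilon_\ell\gain(u)$. A scheme is \emph{$\ell$-good} if
\begin{itemize}
\item[(G1)] $\dfc_\ell(u)\le(\ell+1)b$ for every node $u$, and
\item[(G2)] at every marked leaf, all but at most $\rho_\ell$ coordinates are spoiled or lie in a support.
\end{itemize}
An $\ell$-good scheme is also $(\ell+1)$-good.

\begin{lemma}\label{lem:marked}
Let $k$ be a marked leaf of an $\ell$-good scheme, and let $|V|\ge\rho_\ell+\Delta$. Then $\gain(k)\ge\frac45(|V|-\rho_\ell)$ and $|N_k|\le\gain(k)/4$.
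\end{lemma}
\begin{proof}
We have $|N_k|\le(L+1)b+\gain(k)/5$ by (G1), and $\gain(k)+|N_k|\ge|V|-\rho_\ell$ by (G2). Both bounds follow, since $(L+1)b\le\Delta/100$.
\end{proof}

\begin{lemma}\label{lem:finish}
Frame steps and block steps do not increase the deficit, and a creation increases it by at most $b$. Moreover, every node can be \emph{finished} without increasing the deficit: it can be grown into a tree all of whose leaves meet the requirements for unmarked leaves.
\end{lemma}
\begin{proof}
Only the block step needs an argument. A pending block contributes $|\beta|$ to the deficit, and a rich one contributes $-(\varepsilon_\ell-\frac1{20})|\beta|/\kappa<0$. In the first child, a rich block stays rich. If the block is dropped in the second child, then it was pending, and $N$ grows by at most $|\beta|$. If it is settled, then it contributes, together with the growth of $N$, at most $-(\varepsilon_\ell-\frac1{20})o_\beta$. Here $o_\beta\ge|\beta|/\kappa$.

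To finish a node, apply block steps until no active block is left. Then rewrite, splitting the frame cells along all spoiled coordinates that lie neither in $X$ nor in a support. Finally, separate the frame cells by frame steps, always cutting off the last cell.
\end{proof}

Let $E$ be an unmarked leaf, and take a scheme on the free coordinates of $E$. We can \emph{graft} it onto $E$: add the blocks and the spoiled coordinates of $E$ to all its descriptions, and intersect all its frame cells with the frame cell of $E$. The result is a scheme in which gains and losses add up. This is the counterpart of the Product Lemma of~\cite{ss04}.

\section{Rebuilding a scheme}\label{sec:rebuild}

Grafting one $\ell$-good scheme onto another doubles the bound in (G1). The following lemma resets this bound, at the price of a small increase in $\varepsilon_\ell$.

\begin{lemma}[Rebuilding]\label{lem:rebuild}
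Let $\ell<L$ and $|V|>\rho_{\ell+1}$. Let $\mathcal S$ be an $\ell$-good scheme on $V$ with at least one and at most $2^L$ marked leaves. Then there is a scheme $\mathcal S'$ on $V$ whose marked leaves have the same regions, in the same order, and still satisfy \textup{(G2)}, and in which every node satisfies $\dfc_{\ell+1}\le b$.
\end{lemma}

The proof takes up this section. The new scheme first tests $r$ new blocks, all of which every marked leaf passes. It then follows $\mathcal S$ for as long as the profile resembles some marked leaf further down. A profile that fails a new block leaves early and cheaply. A profile that leaves later has collected enough gain to cancel the old deficit.

\subsection{Choosing the new blocks}

A node of $\mathcal S$ is \emph{live} if its subtree contains a marked leaf. The \emph{footprint} $F_u$ of a node is the union of $N_u$ and all blocks of $u$, including their coordinates outside the supports. Dropped blocks are spoiled. So footprints increase along every path, and $F_u$ contains every block created on the way to $u$.

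Let $\hat u$ be the child of $u$ if the step at $u$ is a creation or a rewriting, and let $\hat u=u$ otherwise. Frame steps and block steps preserve the footprint, so every child of $u$ has footprint $F_{\hat u}$. We have $|F_{\hat u}|\le\loss(\hat u)+\kappa\gain(\hat u)$ and $\gain(\hat u)\le\gain(u)$. With (G1), this gives
\begin{equation}\label{eq:foot}
|F_{\hat u}|\le Lb+2\kappa\gain(u).
\end{equation}
Let $M=4\kappa$. A coordinate is \emph{light at $u$} if it lies in at most $M$ of the blocks created on the way to $u$.

We will choose disjoint sets $B_1,\ldots,B_r\subseteq V$ of size $b$, with union $B$, and a direction $c_i$ for each $i\in B$. Put $\nu=rb/|V|$. Since $|V|\ge L\Delta$,
\begin{equation}\label{eq:nu}
b\nu\le10^{-8}L^{-3}.
\end{equation}
For a marked leaf $k$, let $Z_k$ be the set of all $i\in B$ such that
\begin{itemize}
\item[(Z1)] $i\notin N_k$, $i$ is light at $k$, and $i$ is outgoing in the condition of a block of $k$;
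\item[(Z2)] the direction of $i$ in that block is $c_i$;
\item[(Z3)] no block of $k$ that contains $i$ has a coordinate of $B\setminus\{i\}$ in its support.
\end{itemize}

\begin{claim}\label{cl:sample}
The sets $B_j$ and the directions can be chosen such that $|Z_k\cap B_j|\ge2b/\kappa$ for all marked $k$ and all $j$, and $|F_u\cap B|\le12\nu|F_u|+2L$ for all live $u$.
\end{claim}
\begin{proof}
Draw $rb$ distinct coordinates uniformly at random, divide them into $r$ consecutive groups, and draw the directions independently and uniformly.

The live nodes have at most $(|V|+1)2^L$ different footprints. Each draw falls into $F_u$ with conditional probability at most $2|F_u|/|V|$. By~\eqref{eq:tail}, the second property fails with probability at most $(|V|+1)2^{-L}\le1/4$.

Now fix $k$ and $j$, and let $g=\gain(k)$. As $(|V|-\rho_\ell)/|V|\ge\Delta/\rho_{\ell+1}\ge1/(2L)$, Lemma~\ref{lem:marked} gives $g\ge2|V|/(5L)$. The blocks of $k$ have $g$ outgoing coordinates, at most $g/4$ of which are spoiled. A block that was created on the way to $k$ and contains an unspoiled coordinate is still a block of $k$. These blocks have total size at most $\kappa g$, so at most $\kappa g/M=g/4$ unspoiled coordinates are not light. Hence at least $g/2\ge|V|/(5L)$ coordinates satisfy (Z1).

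Each draw therefore satisfies (Z1) and (Z2) with conditional probability at least $1/(12L)$. By the Chernoff bound, at least $b/(32L)$ elements of $B_j$ do so, except with probability $e^{-b/(96L)}$.

Say that $i'$ \emph{excludes} $i\ne i'$ if some block of $k$ contains $i$ and has $i'$ in its support. Since supports are disjoint, a coordinate excludes at most $b$ others. Expose $B\setminus B_j$, and then the elements of $B_j$ one by one. Each of them is excluded by an earlier element with conditional probability at most $2b\nu$. By~\eqref{eq:tail} and~\eqref{eq:nu}, this happens at most $b/(128L)$ times, except with probability $2^{-b/(128L)}$. The same holds if $B_j$ is exposed in reverse order. Every violation of (Z3) is counted in one of the two orders.

This leaves $b/(64L)=2b/\kappa$ elements in $Z_k\cap B_j$. A union bound over the at most $r2^L$ pairs $(k,j)$ finishes the proof.
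\end{proof}

Fix such a choice. By Lemma~\ref{lem:block}, applied to the sets $Z_k\cap B_j$, each $B_j$ becomes a block with a rich initial union $G_j$.

\subsection{The new regions}

We say that $B_j$ is \emph{open at $u$} if it meets $F_u$, and \emph{closed at $u$} otherwise. A block of $\mathcal S$ is \emph{hit} if it contains a coordinate of $B$ that is light at the node where the block first appears. So, if $i\in B$ is light at $u$, then every block that was created on the way to $u$ and contains $i$ is hit.

The blocks of a marked leaf $k$ that meet $Z_k$ are its \emph{guards}. Let $i\in Z_k$. By (Z1), a block that was created on the way to $k$ and contains $i$ is never dropped on that path. Thus it is a guard of $k$, and it is hit. We write $P_\beta^k$ for the cell in which a guard $\beta$ is settled at $k$.

For a node $u$ and a marked leaf $k$ in its subtree, let $T_{u,k}$ be the set of profiles that contain
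\begin{itemize}
\item the literals $(i,c_i)$ for all $i\in Z_k\cap B_j$ with $B_j$ open at $u$, and
\item the outgoing literals of $P_\beta^k$ for all guards $\beta$ of $k$ that are blocks of $u$.
\end{itemize}
With the union ranging over the marked leaves in the subtree of $u$, define
\[
W_u=\bigcap_{B_j\text{ closed at }u}G_j\ \cap\ \bigcup_kT_{u,k}.
\]
This set is closed under supersets. It is empty if $u$ is not live, and it equals $G_1\cap\cdots\cap G_r$ at the root.

If $v$ is a child of $u$, then $W_v\subseteq W_u$. Indeed, $T_{v,k}\subseteq T_{u,k}$, and $T_{v,k}\subseteq G_j$ whenever $B_j$ is open at $v$. At a marked leaf $k$, every $B_j$ is open because it meets $Z_k$, and $R_k\subseteq T_{k,k}=W_k$.

The new scheme will pass through the regions $R_u\cap W_u$. The next claim provides descriptions for them. An old block and a new block may want opposite directions on the same coordinate, and the guards are there to resolve this conflict. We say that a cell \emph{decides} a set of profiles if it is contained in that set or disjoint from it.

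\begin{claim}\label{cl:describe}
For every live node $u$, the region $R_u\cap W_u$ has a description $u^*$ with the following properties.
\begin{itemize}
\item[(a)] Its blocks are the blocks of $u$ that are not hit, with their conditions at $u$, and the $B_j$ that are closed at $\hat u$, with conditions $G_j$.
\item[(b)] Its spoiled set is the union of $N_u$, the $B_j$ that are open at $\hat u$, and the hit blocks created on the way to $\hat u$.
\item[(c)] Each frame cell lies in a cell of $A_u$ and decides $T_{\hat u,k}$ for all marked $k$ below $u$. If the step at $u$ is a block step on a hit block, each frame cell also decides the cell that this step cuts off.
\item[(d)] If the step at $u$ creates a block that is not hit, then this block is disjoint from the frame and the supports of $u^*$.
\end{itemize}
\end{claim}
\begin{proof}
We refine the chain $A_u$ in four stages.

First, intersect all cells with the conditions of the settled hit blocks of $u$.

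Second, treat the active hit blocks $\beta$ of $u$ one after the other. Let $d_i$ be the directions of $\beta$, and let $I_\beta=\{i\in\beta\cap B:d_i\ne c_i\}$. The \emph{classes} of $\beta$ are $U_\beta$ and its complement. If the step at $u$ is a block step on $\beta$, we replace the class $U_\beta$ by its two parts. Split every cell along all of $\beta\setminus I_\beta$ in the directions $d_i$. If a resulting cell lies within one class, split it along $I_\beta$ in the directions $c_i$. Otherwise we say that it \emph{needs} $I_\beta$, and we split it along $I_\beta$ in the directions $d_i$. Now every cell lies within one class. Delete the cells outside $U_\beta$.

Third, split in direction $c_i$ along every still free coordinate $i$ that is light at $\hat u$ and lies in some $B_j$ open at $\hat u$.

Fourth, if the step at $u$ creates a hit block, split along its still free coordinates in its own directions.

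The result is a chain whose union is the intersection of $\bigcup A_u$ with the conditions of the hit blocks of $u$. All its cells fix the same set of coordinates, and this set is contained in the set from (b). It avoids the supports of the blocks listed in (a), and the block in (d). For this, recall that a block which is not hit contains no coordinate of $B$ that is light at $\hat u$, and that a $B_j$ closed at $\hat u$ avoids $F_{\hat u}$.

If $B_j$ is closed at $u$ but open at $\hat u$, it avoids $F_u$. All its coordinates are then light at $\hat u$ and are split in the third stage. So every cell decides $G_j$.

We now show that every cell decides $T_{u,k}$ and $T_{\hat u,k}$ for each marked $k$ below $u$.

Let $\beta$ be a guard of $k$, and define $I_\beta$ as above. By (Z3), the only coordinate of $B$ that $P_\beta^k$ can fix is one in $Z_k$, and by (Z2) it has direction $c_i$ there. Hence
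\begin{equation}\label{eq:avoid}
P_\beta^k\text{ fixes no coordinate of }I_\beta .
\end{equation}
If $\beta$ is a block of $u$ or of $\hat u$, it follows that our cells fix all coordinates of $P_\beta^k$ in the directions of $\beta$. So the literals that come from guards are decided.

Next, let $i\in Z_k$ lie in some $B_j$ that is open at $\hat u$. Then $i\notin X_u$, because $i\notin N_k$. If $i$ lies in no support of $u$, it gets direction $c_i$ in the third stage. If it lies in the support of a settled block, this block is still settled at $k$, so $i$ has direction $c_i$ by (Z2). If it lies in an active block $\beta$, it gets direction $c_i$ unless $i\in I_\beta$ and the cell needs $I_\beta$.

In this last case $\beta$ is a guard of $k$. We claim that some outgoing literal of $P=P_\beta^k$ is incoming in the cell, which is then disjoint from both $T_{u,k}$ and $T_{\hat u,k}$. Suppose not, and consider the cell just before the split along $I_\beta$. By~\eqref{eq:avoid}, all its profiles contain the smallest profile of $P$. So they lie in $P$ or in earlier cells of $\beta$. Again by~\eqref{eq:avoid}, the cell decides $P$. Thus it lies within $P$, or within the union of the cells before $P$. Since $R_k\subseteq P\cap U_\beta$, the cell $P$ belongs to $U_\beta$. In both cases our cell therefore lies within one class and does not need $I_\beta$, a contradiction.

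Finally, keep only the cells that lie in some $T_{u,k}$ and in $G_j$ for every $B_j$ that is closed at $u$ but open at $\hat u$. They form the frame of $u^*$.
\end{proof}

\begin{claim}\label{cl:deficit}
We have $\dfc_{\ell+1}(u^*)\le0$ for every live node $u$.
\end{claim}
\begin{proof}
Let $q$ be the number of $B_j$ open at $\hat u$ plus the number of hit blocks created on the way to $\hat u$. Each coordinate of $F_{\hat u}\cap B$ accounts for at most one of the former and $M$ of the latter. By Claim~\ref{cl:sample}, \eqref{eq:foot} and~\eqref{eq:nu},
\[
q\le(M+1)\big(12\nu|F_{\hat u}|+2L\big)\le513L\,\big(24\kappa\nu\gain(u)+3L\big).
\]
Using~\eqref{eq:nu} once more, we get
\[
3qb\le\frac{\gain(u)}{10L}+4617L^2b .
\]
Compare $u^*$ with $u$. The spoiled set grows by at most $qb$. Removing the hit blocks raises the deficit by at most $qb$. At least $r-q$ rich blocks are added, and each lowers the deficit by at least $b/(20\kappa)$. By (G1), $\dfc_{\ell+1}(u)\le Lb-\gain(u)/(10L)$. Altogether,
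\[
\dfc_{\ell+1}(u^*)\le Lb-\frac{\gain(u)}{10L}+3qb-\frac{rb}{20\kappa}\le 4618L^2b-\frac{rb}{2560L}\le0.\qedhere
\]
\end{proof}

\subsection{Assembling the new scheme}

\begin{proof}[Proof of Lemma~\ref{lem:rebuild}]
Start from the trivial description. For $j=1,\ldots,r$, create $B_j$ and apply block steps to it until its condition is $G_j$. Always continue in the first child, and finish the second child by Lemma~\ref{lem:finish}. The nodes in which we continue have no spoiled coordinates and at most one pending block. So all nodes so far have deficit at most $b$.

We now go through the live nodes $u$ of $\mathcal S$ from the top. When we reach $u$, we will have a node $u'$ with region $R_u\cap W_u$ that can be rewritten into $u^*$. For the root of $\mathcal S$, the node just constructed is such a node. Rewrite $u'$ into $u^*$.

If $u$ is a marked leaf, we make $u^*$ a marked leaf. Its region is $R_u$, and all its blocks are settled because every $B_j$ is open. Property (G2) is preserved, since the supports that were removed are now spoiled.

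Otherwise we imitate the step at $u$.
\begin{itemize}
\item A frame step, or a block step on a hit block, becomes a frame step. This is possible by Claim~\ref{cl:describe}(c).
\item A block step on a block that is not hit, or the creation of such a block, is copied. This is possible by (a) and (d).
\item For a rewriting, or the creation of a hit block, we do nothing.
\end{itemize}
For each child $v$ of $u$, this gives a node with region $R_v\cap W_u$, unless that set is empty. The $B_j$ that are closed at $v$ are blocks of this node. Its frame cells decide $T_{v,k}=T_{\hat u,k}$ for all marked $k$ below $v$. As $W_v$ is closed under supersets, a frame step divides the node into a first child $v'$ with region $R_v\cap W_v$ and a second child with the rest. We finish the second child. The first child exists exactly if $v$ is live.

We check that $v'$ can be rewritten into $v^*$. Every block of $v^*$ is a block of $v'$, with the same condition. The other blocks of $v'$ are those $B_j$ that open at $\hat v$, and the old blocks dropped by a rewriting at $u$, which lie in $N_v$. By (b), all of them are spoiled in $v^*$, and so are the spoiled coordinates of $v'$.

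This defines $\mathcal S'$. Children are copied in their original order, so the marked leaves keep their order. Every node below the initial part arises from some $u^*$ by at most one creation, by frame and block steps, and by finishing. By Claim~\ref{cl:deficit} and Lemma~\ref{lem:finish}, its deficit is at most $b$.
\end{proof}

\section{The lower bound}\label{sec:bound}

Every scheme defines an AUSO: split each leaf along its free coordinates, in increasing order and in direction $0$, and apply Lemma~\ref{lem:auso}.

An \emph{$\ell$-adversary} on $V$ starts with the trivial scheme, whose root is unmarked, and receives up to $2^\ell$ queries. After each query it updates the scheme, and then answers according to the AUSO of the scheme. We require that
\begin{itemize}
\item the scheme is always $\ell$-good;
\item every queried vertex lies in a marked leaf, and there are no more marked leaves than queries;
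\item the regions of marked leaves remain regions of marked leaves, in the same order.
\end{itemize}
By the last two properties, the current AUSO always agrees with all earlier answers.

\begin{lemma}\label{lem:adversary}
For every $0\le\ell\le L$ and every $V$ there is an $\ell$-adversary.
\end{lemma}
\begin{proof}
Let $\ell=0$, and let $v$ be the only query. For each $i\in V$ in turn, create the block $\{i\}$ with direction $1-v_i$. Its chain consists of the outgoing cell, which is rich, and the incoming cell. One block step cuts off the incoming cell as an unmarked leaf, and a second one settles the block. Mark the final leaf. It contains $v$, and its supports cover $V$. All deficits are at most $1$.

We now construct an $(\ell+1)$-adversary. If $|V|\le\rho_{\ell+1}$, it marks the root of the trivial scheme at the first query and never changes the scheme again.

Otherwise it acts as an $\ell$-adversary for the first $2^\ell$ queries, and then applies Lemma~\ref{lem:rebuild}. From then on it runs a separate $\ell$-adversary on the free coordinates of each unmarked leaf of the rebuilt scheme. A query in a marked leaf of the rebuilt scheme needs no update. Any other query is passed to the adversary of its leaf, which thus receives at most $2^\ell$ queries. The current scheme is obtained by grafting the schemes of these adversaries onto their leaves.

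Gains and losses add up under grafting, and $\varepsilon_{\ell+1}\ge\varepsilon_\ell$. So every node has $\dfc_{\ell+1}\le b+(\ell+1)b$, which is (G1). Property (G2) is inherited, because each fixed coordinate of an unmarked leaf is spoiled or lies in a support. The remaining requirements follow from Lemma~\ref{lem:rebuild} and the induction hypothesis.
\end{proof}

\begin{theorem}\label{thm:main}
There is a constant $c>0$ such that the following holds for all sufficiently large $n$. For every deterministic algorithm there is an AUSO of $Q^n$ on which each of its first $2^{cn^{1/16}}$ vertex evaluations returns at least $3n/4$ outgoing edges. In particular, finding the sink of an AUSO deterministically takes $2^{\Omega(n^{1/16})}$ vertex evaluations.
\end{theorem}
\begin{proof}
Let $L$ be the largest integer with $32L\Delta\le n$. Then $L=\Theta(n^{1/16})$, and $n\le2^{L-3}$ for large $n$. Answer the first $2^L$ queries with an $L$-adversary on $[n]$, and take the AUSO of its final scheme. The algorithm is deterministic, so it makes the same queries on this AUSO.

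Each queried vertex lies in a marked leaf $k$, and so has at least $\gain(k)$ outgoing edges. Since $\rho_L\le n/16$, Lemma~\ref{lem:marked} gives $\gain(k)\ge\frac45\cdot\frac{15}{16}n=\frac34n$. An algorithm that names the sink without evaluating it can be made to evaluate it with one more query.
\end{proof}

An injective function $\phi:Q^n\to\mathbb R$ is completely unimodal if it has exactly one local minimum on every nonempty face. Its values reveal more than the orientation does, since they allow the algorithm to compare distant vertices. This does not help.

\begin{theorem}\label{thm:values}
Every deterministic algorithm that minimizes completely unimodal functions $\phi$ on $Q^n$ needs $2^{\Omega(n^{1/16})}$ queries, even if a query at $v$ returns both $\phi(v)$ and the set of improving neighbors of $v$.
\end{theorem}
\begin{proof}
The chain that defines the AUSO of a scheme orders the vertices. Marked leaves persist in their order and are always split in the same way. So the relative order of two queried vertices never changes. The adversary can therefore give each newly queried vertex a real value such that the values strictly decrease along this order. At the end, extend the values to a function $\phi$ that strictly decreases along the final chain. By Lemma~\ref{lem:auso}, $\phi$ induces the final AUSO. Hence it is completely unimodal and agrees with all answers.
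\end{proof}

\section{Conclusions}

We have shown that the deterministic query complexity of AUSO, and of completely unimodal functions on cubes, is $2^{n^{\Theta(1)}}$. A deterministic quasipolynomial algorithm for a problem with this structure must therefore use more than the structure itself. The result also limits parameterized algorithms such as those of~\cite{gt}. Niceness and the size of a reachmap are at most $n$, so no deterministic algorithm solves all AUSO with $2^{p^{o(1)}}\mathrm{poly}(n)$ evaluations, where $p$ is either parameter.

Two questions remain. First, we have not tried to optimize the exponent $1/16$. Can it be raised above $1/2$? This would show that the bound for Random Facet cannot be matched deterministically. New ideas seem necessary, since our adversary allows for at least $L$ incoming edges on each of $L$ levels.

Second, does a stretched-exponential lower bound hold for randomized algorithms? The first statement of Theorem~\ref{thm:main} certainly fails for them. The outmap of a USO is a bijection, so one uniformly random vertex has fewer than $3n/4$ outgoing edges with probability at least $1-e^{-n/8}$.

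\end{document}
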